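\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\Perf}{\operatorname{Perf}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\colim}{\operatorname*{colim}}

\begin{document}

\title{Triangulated categories without completions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Using actions and objects that exist only in truncated homotopy categories, we construct idempotent complete triangulated categories which are not the compact objects of any compactly generated triangulated category. There is a countable example, there is a rigid tensor triangulated example, and for every $n$ there is an example with an $n$-truncated model.
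\end{abstract}

\maketitle

\section{Introduction}

A small triangulated category $\mc C$ is usually studied inside a compactly generated triangulated category $\mc T$ with $\mc T^c\simeq\mc C$, where one has Brown representability, Bousfield localization and, in the presence of a tensor product, the idempotents of \cite{BF}. Following \cite[\S3]{SS} we call such a $\mc T$ a completion of $\mc C$. Completions exist if $\mc C$ is idempotent complete and has a model. Their uniqueness is the subject of Margolis' conjecture on finite spectra \cite{Mar}, see \cite{SS} and \cite{CNS}. This article is about existence: does every essentially small, idempotent complete triangulated category have a completion?

As far as we know this question has been open. In \cite{BIK} the missing completion is replaced by the category of cohomological functors. The Cauchy completions of \cite{Kra} and \cite{Nee20} enlarge certain triangulated categories, but do not supply arbitrary coproducts. The recent article \cite{CNS} stresses that the passage from $\mc T^c$ to $\mc T$ is understood only in the presence of a model. Triangulated categories without a model were found in \cite{MSS}, and linear ones without a dg enhancement in \cite{RV}. Those results do not decide the question, since a completion need not have a model either.

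We show that the answer is no. Theorem \ref{countable} gives a countable counterexample, linear over any prime field, for which already countable coproducts cannot be adjoined. One might blame this on the weakness of Verdier's axioms. Theorem \ref{truncated} gives for every $n$ a counterexample that has an $n$-truncated model. Theorem \ref{tensor} gives a rigid tensor triangulated counterexample, so not every small rigid tensor triangulated category is the compact part of a big one. No model, linear structure or tensor product is assumed on the hypothetical completion.

Our point of view is related to that of Biedermann \cite{Bie}. Truncating resolutions leads to a tower of homotopy categories, and the realization problem splits into the problems of lifting from one stage to the next, compare \cite{BDG}. We take an action or an object that exists at a finite stage and does not lift, and we adjoin it to a triangulated category as a stalk at infinity. Finite diagrams do not notice the defect, so the result is still triangulated. Coproducts do notice it. Since a completion has no model, we cannot use the model structures of \cite{Bie} in it, and we form truncated resolutions with exact triangles instead.

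Two ideas are borrowed. Exact functors out of the derived category of a function field, obstructed by a Hochschild class, were used in \cite{RV}. The gluing construction there needs functors with a high degree of coherence, whereas ours accepts every exact functor. Homological functors that are not representable in a derived category were found in \cite{CKN}. We need such a functor that is representable in no completion at all.

\section{Completions and truncated resolutions}

This section fixes the terminology and describes our two tools. Throughout, $k$ is a field.

\subsection{Completions and truncated models}

\begin{definition}
A {\bf compact embedding} of a triangulated category $\mc C$ is a fully faithful exact functor from $\mc C$ to a triangulated category with coproducts, all of whose values are compact objects.
\end{definition}

A completion gives a compact embedding. We will always rule out compact embeddings, and we treat them as inclusions.

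A stable $\infty$-category $\mc S$ has a tower of truncated homotopy categories
$$\mc S\to\dots\to h_n\mc S\to\dots\to h_2\mc S\to h_1\mc S .$$
Here $h_n\mc S$ is the $n$-category obtained by $(n-1)$-truncating all mapping spaces, see \cite[2.3.4]{Lur}.

\begin{definition}\label{model}
An {\bf\boldmath $n$-truncated model} of a triangulated category $\mc C$ is a coherent filtered diagram of $n$-categories $\mc C_\lambda$ together with an equivalence $h_1\colim\mc C_\lambda\simeq\mc C$, such that
\begin{enumerate}
\item[(i)] $\mc C_\lambda\simeq h_n\mc S_\lambda$ for a stable $\infty$-category $\mc S_\lambda$,
\item[(ii)] each transition functor is induced by an exact functor $\mc S_\lambda\to\mc S_\mu$,
\item[(iii)] the functors $h_1\mc S_\lambda\to\mc C$ are exact.
\end{enumerate}
\end{definition}

\begin{remark}
For $n=\infty$ the colimit is a stable $\infty$-category. If $\mc C$ is idempotent complete, the ind-objects of this colimit provide a completion.
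\end{remark}

\subsection{Truncated resolutions}\label{resolutions}

Let $\mc T$ be a triangulated category with coproducts. Let $\mc P$ be an essentially small full additive subcategory of compact objects with $\mc T(\Sigma^i\mc P,\mc P)=0$ for $i\neq0$. We write $\Mod\mc P$ for the abelian category of additive functors from $\mc P^{\rm op}$ to abelian groups, and we set
$$H_iY=\mc T(\Sigma^i-,Y)|_{\mc P}\in\Mod\mc P .$$
Let $G$ be a coproduct of objects of $\mc P$. Then $H_0G$ is projective, $H_iG=0$ for $i\neq0$, and $\mc T(G,Y)=\Hom(H_0G,H_0Y)$.

\begin{definition}
Let $m\ge1$. An {\bf\boldmath $m$-truncated resolution} of $Y=Y_0$ consists of exact triangles
$$Y_{j+1}\to G_j\to Y_j\to\Sigma Y_{j+1},\qquad 0\le j<m,$$
where $G_j$ is a coproduct of objects of $\mc P$ and $H_0G_j\to H_0Y_j$ is surjective.
\end{definition}

Such resolutions always exist. Suppose that $H_iY=0$ for $0<i<m$. We have $H_iY_{j+1}\cong H_{i+1}Y_j$ for $i\ge1$, so the long exact sequences splice to an exact sequence
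\begin{equation}\label{yoneda}
0\to H_mY\to H_0Y_m\to H_0G_{m-1}\to\dots\to H_0G_0\to H_0Y\to0 .
\end{equation}
We denote its Yoneda class by $\kappa(Y)\in\Ext^{m+1}(H_0Y,H_mY)$. This is the classical first $k$-invariant.

\begin{lemma}\label{kappa}
\begin{enumerate}
\item[(i)] Let $f\colon Y\to Y'$ be a map between objects with $H_i=0$ for $0<i<m$. Then $(H_mf)_*\kappa(Y)=(H_0f)^*\kappa(Y')$. In particular $\kappa(Y)$ does not depend on the resolution.
\item[(ii)] Suppose that $\mc P\subset\mc T$ extends to a compact embedding of $K^b(\mc P)$. Let $S$ and $E$ be modules with finite resolutions by objects of $\mc P$, and let
$$\Sigma^mE\to Y\to S\xrightarrow{\ \xi\ }\Sigma^{m+1}E$$
be exact in $K^b(\mc P)$. Then $\kappa(Y)=\pm\xi$, with a sign depending only on $m$.
\end{enumerate}
\end{lemma}

\begin{proof}
A map $Y_j\to Y_j'$ lifts to $G_j\to G_j'$ by projectivity and then extends to a map of triangles. So $f$ induces a map of the sequences \eqref{yoneda}, which proves (i).

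For (ii) let $G_\bullet\to S$ be a finite resolution by objects of $\mc P$. Represent $\xi$ by an exact sequence $0\to E\to A\to G_{m-1}\to\dots\to G_0\to S\to0$. Up to the usual signs $Y$ is the complex $A\to G_{m-1}\to\dots\to G_0$. Removing its terms one by one from the right gives an $m$-truncated resolution inside $K^b(\mc P)$, for which \eqref{yoneda} is the given sequence.
\end{proof}

\subsection{Adding a stalk at infinity}\label{stalk}

Let $U$ be a locally compact, totally disconnected Hausdorff space. The letter $W$ always denotes a compact open subset of $U$. These subsets form a directed set.

\begin{definition}
A {\bf sheaf of triangulated categories} on $U$ consists of triangulated categories $\mc D(W)$ and transitive exact restriction functors, such that the functors $\mc D(W\sqcup W')\to\mc D(W)\times\mc D(W')$ are equivalences.
\end{definition}

For an arbitrary open set $O$ let $\mc D(O)$ be the category of families $(Y_W)_{W\subset O}$ with transitive isomorphisms $Y_{W'}|_W\cong Y_W$. It is additive and has a suspension, but we do not claim that it is triangulated. There are equivalences
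\begin{equation}\label{split}
\mc D(U)\simeq\mc D(W)\times\mc D(U\setminus W).
\end{equation}
We call $\mc D_\infty=\colim_W\mc D(U\setminus W)$ the category of {\bf germs at infinity}.

\begin{definition}
Let $\mc E$ be a triangulated category. Let $F\colon\mc E\to\mc D(U)$ be a functor with an isomorphism $F\Sigma\cong\Sigma F$, such that all components $\mc E\to\mc D(W)$ are exact. We set
$$\mc C(F)=\mc D(U)\times_{\mc D_\infty}\mc E .$$
An object is a triple $(Y,A,\gamma)$, where $\gamma$ is an isomorphism between the germs of $Y$ and $FA$. A morphism is a pair of morphisms compatible with these isomorphisms. We call $A$ the {\bf stalk at infinity}. A triangle in $\mc C(F)$ is {\bf exact} if its images in $\mc E$ and in all $\mc D(W)$ are exact.
\end{definition}

\begin{lemma}\label{glue}
The category $\mc C(F)$ is triangulated, and extension by zero embeds each $\mc D(W)$ as a full triangulated subcategory. If $\mc E$ and all $\mc D(W)$ are idempotent complete, then so is $\mc C(F)$. If they are rigid tensor triangulated categories, and if $F$ and the restrictions are symmetric monoidal, then $\mc C(F)$ is a rigid tensor triangulated category.
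\end{lemma}

\begin{proof}
The category $\mc C(F)$ is the filtered colimit of the categories
\begin{equation}\label{stages}
\mc C_W=\mc D(U)\times_{\mc D(U\setminus W)}\mc E\ \simeq\ \mc D(W)\times\mc E ,
\end{equation}
where the equivalence comes from \eqref{split}. The image in $\mc D(W')$ of a pair $(Y,A)$ is $Y$ on $W'\cap W$ and $FA$ on $W'\setminus W$. Hence a triangle of $\mc D(W)\times\mc E$ is exact if and only if its image in $\mc C(F)$ is exact. Exact triangles are clearly closed under isomorphism. Each remaining axiom starts from a finite diagram. This diagram comes from some $\mc C_W$, where the axiom holds. The same argument splits idempotents and provides duals for the componentwise tensor product. The statement about extension by zero follows from \eqref{split}.
\end{proof}

\begin{remark}\label{support}
A morphism in $\mc C(F)$ whose stalk at infinity vanishes is zero outside of some $W$.
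\end{remark}

\section{Triangulated categories without completions}

We will now apply lemma \ref{glue} three times. In each case $F$ exists on the level of homotopy categories and does not lift through the whole tower.

\subsection{A countable example}

We call a category countable if it is equivalent to one with countably many morphisms.

\begin{theorem}\label{countable}
There is an essentially small, idempotent complete, $k$-linear triangulated category $\mc C$, countable if $k$ is, with an object $X$ that has the following property. If $\mc C$ is a full triangulated subcategory of a triangulated category $\mc T$ with countable coproducts, then $\mc T(X,-)$ does not preserve countable coproducts. In particular $\mc C$ has no compact embedding and no completion.
\end{theorem}

We first construct $\mc C$. Let $K=k(x_1,x_2,x_3)$, with partial derivatives $\partial_i$. Let $B=K\oplus K\varepsilon$ be the square zero extension of $K$ given by the Hochschild cocycle $\partial_1\cup\partial_2$, so
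$$(a+a'\varepsilon)(b+b'\varepsilon)=ab+(ab'+a'b+\partial_1a\,\partial_2b)\varepsilon .$$
We write $e_i$ for the element $x_i+0\varepsilon$ of $B$. Then $[e_1,e_2]=\varepsilon$. Let $M=K\otimes_kK$ and let $\mu\colon M\to K$ be the multiplication.

\begin{definition}
We define a $k$-linear category with two objects $P$ and $Q$ by
$$\End(P)=K,\quad\End(Q)=B,\quad\Hom(P,Q)=Kd,\quad\Hom(Q,P)=M .$$
The ring $B$ acts on $Kd$ and on $M$ through $B\to K$. For $a\in K$ and $t\in M$ the remaining composites are
$$(ad)\circ t=a\mu(t)\varepsilon\qquad\text{and}\qquad t\circ(ad)=0 .$$
This is associative, because $\mu$ is a bimodule map and $\varepsilon$ annihilates $Kd$ and $M$. Let $\mc D_0$ be the homotopy category of bounded complexes of finite sums of copies of $P$ and $Q$. We define $N$ by the exact triangle
$$P\xrightarrow{\ d\ }Q\xrightarrow{\ v\ }N\to\Sigma P .$$
\end{definition}

The rings $K$ and $B$ are local. So $\mc D_0$ is the category of perfect complexes over $\End(P\oplus Q)$, and it is idempotent complete. A chain endomorphism of $N=(P\to Q)$ is an element of $B$ together with its image in $K$, and the null homotopic ones are the multiples of $\varepsilon$. Therefore
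$$\End(N)=K\qquad\text{and}\qquad ve_i=x_iv .$$

\begin{remark}
This action of $K$ on $N$ is the one that does not lift. The obstruction is the class in $H\!H^3(K;\ker\mu)$ of the crossed extension $0\to\ker\mu\to M\to B\to K\to0$, see \cite{BM}. We will not need this description. The proof detects the obstruction by a Jacobi identity.
\end{remark}

\begin{definition}
Let $U=\mathbb N$ and $\mc D(W)=\mc D_0^W$. Let $\mc E$ be the bounded derived category of finite dimensional $K$-vector spaces. Let $F\colon\mc E\to\mc D_0^{\mathbb N}$ be the additive functor which sends $\Sigma^jK$ to the constant sequence $\Sigma^jN$, with the above action of $K$. Its components are exact, since all exact triangles in $\mc E$ split. We set
$$\mc C=\mc C(F)\qquad\text{and}\qquad X=(FK,K,{\rm id}).$$
\end{definition}

By lemma \ref{glue} the category $\mc C$ is triangulated and idempotent complete. By \eqref{stages} it is countable if $k$ is.

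For $Y$ in $\mc D_0$ we write $Y^{(n)}$ for the copy of $Y$ supported at $n\in\mathbb N$. The field $K$ acts on $X$, and there are $K$-equivariant inclusions and projections
$$\sigma_n\colon N^{(n)}\to X,\qquad\pi_n\colon X\to N^{(n)} .$$
Let $\eta_r$ be the idempotent $1-\sum_{n<r}\sigma_n\pi_n$ of $X$. By remark \ref{support} a map $f$ out of $X$ with vanishing stalk at infinity satisfies $f\eta_r=0$ for large $r$.

\begin{proof}[Proof of \ref{countable}]
Suppose that $\mc C\subset\mc T$ and that $\mc T(X,-)$ preserves countable coproducts. Let $\widetilde Q=\coprod_nQ^{(n)}$, with inclusions $\iota_n$ and projections $p_n$, and let $B$ act diagonally on it. Define $u\colon\widetilde Q\to X$ by $u\iota_n=\sigma_nv$ and choose an exact triangle
$$\Sigma^{-1}X\xrightarrow{\ \delta\ }Z\xrightarrow{\ w\ }\widetilde Q\xrightarrow{\ u\ }X .$$
Since $ue_i=x_iu$, there are endomorphisms $z_1,z_2,z_3$ of $Z$ with
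$$wz_i=e_iw\qquad\text{and}\qquad z_i\delta=\delta\,\Sigma^{-1}x_i .$$
Let $(i,j,l)$ be a cyclic permutation of $(1,2,3)$. The $x_i$ commute, so $[z_j,z_l]\delta=0$. Hence $[z_j,z_l]=s_iw$ for some $s_i\colon\widetilde Q\to Z$. We compute
$$(ws_3-\varepsilon)w=w[z_1,z_2]-[e_1,e_2]w=0,$$
and by the Jacobi identity
$$\sum_i(z_is_i-s_ie_i)w=\sum_{(i,j,l)}[z_i,[z_j,z_l]]=0 .$$
So there are maps $a\colon X\to\widetilde Q$ and $b\colon X\to Z$ with
\begin{equation}\label{relations}
ws_3-\varepsilon=au\qquad\text{and}\qquad\sum_i(z_is_i-s_ie_i)=bu .
\end{equation}

We claim that $a\sigma_n=0$ and $b\sigma_n=0$ for large $n$. The maps $a$ and $wb$ factor through a finite subcoproduct of $\widetilde Q$, whose stalk at infinity is zero. Hence $a\eta_r=0$ and $wb\eta_r=0$ for some $r$. Then $b\eta_r=\delta c$ for a map $c\colon X\to\Sigma^{-1}X$. This map lies in $\mc C$, and its stalk at infinity lies in $\mc E(K,\Sigma^{-1}K)=0$. Thus $c\eta_{r'}=0$ for some $r'\ge r$, and the claim holds for all $n\ge r'$. We fix such an $n$.

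Since $\pi_nu=vp_n$, there is a map $\rho\colon Z\to P^{(n)}$ such that $(\rho,p_n,\pi_n)$ is a map of exact triangles. In particular $d\rho=p_nw$. Both $p_n$ and $\pi_n$ induce isomorphisms on $\mc T(-,Y^{(n)})$ for every $Y$ in $\mc D_0$. By the five lemma so does $\rho$. Taking $Y=P$ we find $\rho z_i=y_i\rho$ for some $y_i\in K$. Now
$$dy_i\rho=p_nwz_i=e_ip_nw=e_id\rho=dx_i\rho .$$
Taking $Y=Q$ we can cancel $\rho$. So $dy_i=dx_i$, and therefore $y_i=x_i$.

Set $t_i=\rho s_i\iota_n\in\Hom(Q,P)=M$. We compose both equations \eqref{relations} with $\iota_n$ on the right, and with $p_n$ and $\rho$ respectively on the left. The right hand sides become zero by the choice of $n$. The first equation becomes $dt_3=\varepsilon$. Thus
$$\mu(t_3)=1\qquad\text{and}\qquad\sum_i(x_it_i-t_ix_i)=0 .$$
The $k$-linear map $M\to K$ given by $f\otimes g\mapsto\partial_3(f)g$ sends $x_it-tx_i$ to $\partial_3(x_i)\mu(t)$. Applied to the second equation it gives $\mu(t_3)=0$. This is a contradiction.
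\end{proof}

\begin{remark}
The proof does not use the octahedral axiom in $\mc T$. It does use the compactness of $X$, and we leave open whether $\mc C$ embeds in a triangulated category with coproducts when this condition is dropped.
\end{remark}

\begin{remark}
One can also have a single generator. Replace $\mc E$ by $\mc E\times\mc D_0$ and send the second factor to constant sequences. The resulting category contains $\mc C$. By \eqref{stages} it is generated as a thick subcategory by the sum of $X$ and the constant sequence $P\oplus Q$.
\end{remark}

\subsection{Examples with truncated models}\label{section:truncated}

The obstruction above sits at the bottom of the tower. We will now move it arbitrarily far up.

\begin{theorem}\label{truncated}
For every $m\ge1$ there is an essentially small, idempotent complete, $k$-linear triangulated category that has an $m$-truncated model and no compact embedding.
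\end{theorem}

The proof occupies this subsection. We adjoin an object that represents a homological functor which cannot be represented in any completion. On a countable category of compact objects every homological functor is representable \cite{Nee97}, so $U$ has to be large. The choice of the points $v_i$ in the next proof is the usual free set argument, compare \cite{Kur}.

\begin{lemma}\label{space}
There is a locally compact, totally disconnected Hausdorff space $U$ with an exact sequence
\begin{equation}\label{sheaves}
0\to k\to E^0\to E^1\to\dots\to E^{m+1}\to k\to0
\end{equation}
of locally constant sheaves of finite dimensional $k$-vector spaces whose class in $H^{m+2}(U;k)$ is not zero.
\end{lemma}

\begin{proof}
Let $L$ be a triangulation of the $(m+2)$-dimensional torus with vertices $0,\dots,r$. Let $I$ be the disjoint union of sets $I_0,\dots,I_r$ with $|I_i|=\aleph_i$, and let $p\colon I\to\{0,\dots,r\}$ be the projection. Let $U\subset2^I$ be the space of all nonempty subsets $J$ such that $p(J)$ is a simplex of $L$. Then $U\cup\{\emptyset\}$ is closed in $2^I$, and $U$ is covered by the compact open sets $U_v=\{J\mid v\in J\}$.

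For a tuple $\tau$ in $I$ the intersection $U_\tau$ is nonempty if and only if $p(\tau)$ spans a simplex. Sheaves on compact totally disconnected spaces are acyclic, so the \v Cech complex of this cover computes $H^*(U;k)$. We use ordered cochains on $L$. Then $c\mapsto c\circ p$ defines a ring homomorphism
$$H^*(L;k)\to H^*(U;k).$$

We claim that it is injective in each degree $q>0$. Suppose that $c\circ p$ is the coboundary of $\beta$. For each $q$-tuple $\tau$ the locally constant function $\beta(\tau)$ on $U_\tau$ depends only on the coordinates in a finite set $D(\tau)\subset I$. We choose $v_i\in I_i$ by descending induction, such that $v_i\notin D(\tau)$ for all $q$-tuples $\tau$ in
$$I_0\cup\dots\cup I_{i-1}\cup\{v_{i+1},\dots,v_r\}.$$
This excludes fewer than $\aleph_i$ elements. Now let $\sigma$ be a $(q+1)$-tuple of chosen points with $U_\sigma\ne\emptyset$, and let $\tau$ be a face of $\sigma$. Write $J_\sigma$ and $J_\tau$ for their sets of entries. These two points of $U_\tau$ agree on $D(\tau)$, so $\beta(\tau)(J_\sigma)=\beta(\tau)(J_\tau)$. Evaluating the coboundary of $\beta$ on $\sigma$ at the point $J_\sigma$, we see that $c$ is the coboundary of the cochain $p(\tau)\mapsto\beta(\tau)(J_\tau)$. This proves the claim.

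Hence there are $m+2$ classes in $H^1(U;k)$ with nonzero product. Each is represented by an extension of $k$ by $k$, which is locally split. Splicing these extensions gives \eqref{sheaves}.
\end{proof}

\begin{definition}
Let $\mc A$ be the abelian category of cochain complexes $A^0\to\dots\to A^{m+1}$ of sheaves of $k$-vector spaces on $U$. Let $S\in\mc A$ be the constant sheaf $k$ in degree $0$, and let $E\in\mc A$ be the complex $E^\bullet$ from \eqref{sheaves}. We write $A_W$ for the restriction of $A$ to $W$, extended by zero.

Let $\mc A(W)$ be the category of such complexes on $W$ whose terms are locally constant of finite rank, and set $\mc D(W)=D^b(\mc A(W))$.
\end{definition}

This is a sheaf of idempotent complete triangulated categories. Note that $S$ and $E$ are single objects of an abelian category. The suspension $\Sigma$ has nothing to do with their internal grading.

For $0\le i\le m$ let $P_i\in\mc A$ be the complex $k=k$ in degrees $i$ and $i+1$. Let $P_{m+1}$ be $k$ in degree $m+1$. Then $\Hom((P_i)_W,A)=\Gamma(W;A^i)$. So the objects $(P_i)_W$ are finitely generated projective generators of $\mc A$. Let $\mc P$ be the category of their finite sums. Then $\mc A\simeq\Mod\mc P$. Every object of $\mc A(W)$ has a finite resolution by objects of $\mc P$, and $K^b(\mc P)$ is the union of the categories $\mc D(W)$.

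The resolution $0\to P_{m+1}\to\dots\to P_0\to S\to0$ identifies $\Ext$ groups out of $S$ with hypercohomology:
\begin{equation}\label{ext}
\Ext^j(S,E)=\mathbb H^j(U;E^\bullet),\qquad\Ext^j(S_W,E_W)=\mathbb H^j(W;E^\bullet).
\end{equation}
The second group is $H^0(W;k)$ for $j=0$ and $j=m+1$, and zero otherwise. Let $\xi_W\in\Ext^{m+1}(S_W,E_W)$ correspond to the constant function $1$. These classes are compatible with restriction. We choose exact triangles
\begin{equation}\label{N}
\Sigma^mE_W\xrightarrow{\ f\ }N_W\xrightarrow{\ g\ }S_W\xrightarrow{\ \xi_W\ }\Sigma^{m+1}E_W .
\end{equation}

\begin{lemma}\label{family}
The objects $N_W$ form an object $N$ of $\mc D(U)$, compatibly with the triangles \eqref{N}. Moreover $\Hom(\Sigma^iN_W,N_W)=0$ for $0<i<m$.
\end{lemma}

\begin{proof}
For $W\subset W'$ there is an isomorphism $N_{W'}|_W\cong N_W$ compatible with \eqref{N}. Transitivity follows if it is unique. So let $\varphi$ be an endomorphism of $N_W$ with $\varphi f=0$ and $g\varphi=0$. Then $\varphi=tg$ with $t\colon S_W\to N_W$. Since $gtg=0$, the map $gt$ factors through a map $\Sigma^{m+1}E_W\to S_W$, and so it vanishes. Therefore $t$ comes from $\Ext^m(S_W,E_W)=0$, and $\varphi=0$.

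By \eqref{N} the group $\Hom(\Sigma^iN_W,N_W)$ is built from $\Ext^{m-i}(S_W,E_W)$ and from $\Ext$ groups of negative degree. They all vanish for $0<i<m$.
\end{proof}

\begin{lemma}\label{nonrep}
Let $K^b(\mc P)\subset\mc T$ be any compact embedding. Then there is no object $X$ of $\mc T$ with the following two properties:
\begin{enumerate}
\item[(i)] $H_0X\cong S$, $H_mX\cong E$, and $H_iX=0$ for $0<i<m$.
\item[(ii)] For every $W$ there is a map $N_W\to X$ which induces the inclusions $S_W\to S$ and $E_W\to E$.
\end{enumerate}
\end{lemma}

\begin{proof}
An $m$-truncated resolution of $X$ in $\mc T$ would give a class $\kappa(X)$ in $\Ext^{m+1}(S,E)$. By lemma \ref{kappa} it restricts to $\pm\xi_W$ on every $W$, with a fixed sign. So by \eqref{ext} the constant function $1$ would lie in the image of the first map of the exact sequence
$$\mathbb H^{m+1}(U;E^\bullet)\to H^0(U;k)\to H^{m+2}(U;k).$$
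But up to sign the second map sends $1$ to the class of \eqref{sheaves}, which is not zero.
\end{proof}

\begin{proof}[Proof of \ref{truncated}]
Let $\Perf(k)$ be the stable $\infty$-category of perfect complexes over $k$. Let $\mc E=h_1\Perf(k)$ and define $F\colon\mc E\to\mc D(U)$ by $FA=A\otimes_kN$. By lemma \ref{glue} the category $\mc C(F)$ is triangulated and idempotent complete, and it contains $K^b(\mc P)$.

Consider $X=(N,k,{\rm id})$. Each $N_W$ is a summand of $X$, and $\Hom(Y,X)=\Hom(Y,N_W)$ for $Y$ in $\mc D(W)$. So $X$ has the properties (i) and (ii) of lemma \ref{nonrep}. Therefore $\mc C(F)$ has no compact embedding.

It remains to construct the truncated model. Let $\mc S(W)$ be the $k$-linear stable $\infty$-category of bounded complexes of projective objects in $\mc A(W)$. It is functorial in $W$, and $h_1\mc S(W)=\mc D(W)$. Let $B_W$ be the component of $N_W$ in the space of objects of $\mc S(W)$. Sending $Y$ to the functor $-\otimes_kY$ gives a map
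$$B_W\to\Map\bigl(h_m\Perf(k),h_m\mc S(W)\bigr),$$
natural in $W$. Its target is $m$-truncated. By lemma \ref{family} we have
$$\pi_jB_W=\Hom(\Sigma^{j-1}N_W,N_W)=0\qquad\text{for }2\le j\le m .$$
So the map factors naturally through $\tau_{\le m}B_W\simeq\tau_{\le1}B_W$. The family $N$ is a point of the homotopy limit of the groupoids $\tau_{\le1}B_W$. Write $\mc D_m(O)=\lim_{W\subset O}h_m\mc S(W)$. We have obtained a lift
$$F_m\colon h_m\Perf(k)\to\mc D_m(U)$$
of $F$, each component of which is induced by an exact functor.

The analogue of \eqref{split} holds for $\mc D_m$. Hence the homotopy pullbacks
$$\mc D_m(U)\times_{\mc D_m(U\setminus W)}h_m\Perf(k)\ \simeq\ h_m\bigl(\mc S(W)\times\Perf(k)\bigr)$$
form a coherent filtered diagram of $m$-categories. The transition functor for $W\subset W'$ is induced by the exact functor
$$(Y,A)\mapsto\bigl(Y\oplus(A\otimes_kN_{W'\setminus W}),A\bigr).$$
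On homotopy categories we recover the diagram \eqref{stages}, whose colimit is $\mc C(F)$. So the conditions of definition \ref{model} hold.
\end{proof}

\subsection{A rigid tensor example}

A tensor triangulated category is a triangulated category with a symmetric monoidal structure that is exact in each variable. It is rigid if all objects are dualizable.

\begin{theorem}\label{tensor}
Let $k$ have characteristic zero. There is an essentially small, idempotent complete, $k$-linear rigid tensor triangulated category whose underlying triangulated category has no compact embedding.
\end{theorem}

We have to adjoin the family $N$ together with its dual and their tensor products, while the stalk at infinity stays semisimple. For this we use Deligne's category $\mc V_t={\rm Rep}(GL_t)$ for $t\in k$. It is the idempotent complete, additive, $k$-linear symmetric monoidal category freely generated by a dualizable object $V_t$ of dimension $t$. It is rigid, $\End(\mathbf 1)=k$ and $\Hom(\mathbf 1,V_t)=0$. For $t\notin\mathbb Z$ it is semisimple abelian. All this can be found in \cite[\S10]{Del}.

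\begin{proof}[Proof of \ref{tensor}]
We use the objects of subsection \ref{section:truncated} with $m=1$. For a finite partition of $W$ into compact open sets take the product of copies of $\mc V_{1/2}$, one for each part. Let $\mc V(W)$ be the colimit of these products under refinement. It contains the locally constant sheaves of finite rank on $W$ as a direct factor, namely the isotypic component of the unit. Let $\mc A'(W)$ be the category of all bounded cochain complexes in $\mc V(W)$. This is a rigid symmetric monoidal abelian category. So the categories
$$\mc D'(W)=D^b(\mc A'(W))$$
form a sheaf of idempotent complete rigid tensor triangulated categories.

The functor $\mc D(W)\to\mc D'(W)$ is fully faithful. Indeed, an object of $\mc A(W)$ has a projective resolution in $\mc A'(W)$ by contractible complexes of locally constant sheaves in degrees $\ge0$. Cutting off the degrees $>m+1$ gives a projective resolution in $\mc A(W)$, and it does not change the maps to objects of $\mc A(W)$.

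The family $N$ is a dualizable object of $\mc D'(U)$. By \eqref{sheaves} and \eqref{N} its dimension is $\dim S-\dim E=1-2=-1$. Let $V$ be the constant family $V_{1/2}$ in degree $0$. Then $N\oplus V$ has dimension $-1/2$. The category $\mc D'(U)$ is idempotent complete, so we obtain a symmetric monoidal functor
$$\mc V_{-1/2}\to\mc D'(U),\qquad V_{-1/2}\mapsto N\oplus V .$$
Since $\mc V_{-1/2}$ is semisimple, $\mc E=D^b(\mc V_{-1/2})$ is the category of its bounded graded objects with the Koszul symmetry, and all exact triangles in $\mc E$ split. Hence our functor extends degreewise to a symmetric monoidal functor $F\colon\mc E\to\mc D'(U)$ with exact components.

By lemma \ref{glue} the category $\mc C(F)$ is an idempotent complete rigid tensor triangulated category, and it contains $K^b(\mc P)$. Consider the object
$$X=(N\oplus V,\,V_{-1/2},\,{\rm id}).$$
There are no nonzero maps from $\mc D(W)$ to $V_W$, because they lie in different direct factors of $\mc D'(W)$. So $X$ has the properties (i) and (ii) of lemma \ref{nonrep}, and $\mc C(F)$ has no compact embedding.
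\end{proof}

\end{document}
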